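\documentclass[11pt,leqno]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HFD}{H_{\mathrm{FD}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fF}{\mathfrak{F}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Rigidity of diffusive random walks on solvable groups}
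\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely generated solvable group on which a symmetric,
finitely supported, generating random walk is diffusive has no non-constant
harmonic function of sublinear growth, and has Shalom's property $\HFD$. For
solvable groups, this settles the open half of a conjecture of Kozma and
answers a question of Erschler.

Property $\HFD$ comes from two results which do not require solvability. In a
Liouville group, every abelian normal subgroup acts by translations in the
affine action defined by a harmonic cocycle. In any group, an element whose
normal closure is torsion-free abelian of infinite rank forces the entropy to
grow at least like $\sqrt n\log n$, and this bound is sharp.

As applications, we show that solvable Liouville groups of finite Hirsch
length have property $\HFD$. Shalom conjectured this without the Liouville
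hypothesis, in which case it is false. We also show that a torsion-free
solvable group with the maximal condition on normal subgroups is diffusive if
and only if it has finite Pr\"ufer rank.
\end{abstract}

\section{Introduction}

The rate of escape of a random walk is the mean distance it has travelled
after $n$ steps. On an infinite group it is at least of order $\sqrt n$, by Lee
and Peres~\cite{LP}, and it can follow essentially any regular function between
$\sqrt n$ and $n$~\cite{BZ21}. The groups which attain the lower bound are
expected to be very special.

Throughout, $G$ is a finitely generated group and $\mu$ is an
\emph{admissible} probability measure on $G$: it is symmetric, and its support
is a finite generating set. We write $|g|$ for the corresponding word length,
$(w_n)$ for the random walk started at the identity $e$, and
\[
L_\mu(n)=\E|w_n|,\qquad
H_\mu(n)=-\sum_{g\in G}\mu^{*n}(g)\log\mu^{*n}(g)
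\]
for its rate of escape and its entropy. The walk is \emph{diffusive} if
$L_\mu(n)=O(\sqrt n)$. It is \emph{Liouville} if all bounded $\mu$-harmonic
functions are constant.

Many solvable groups are diffusive: nilpotent groups~\cite{HSC}, lamplighters
over $\Z$ with finite lamps, polycyclic groups~\cite{Thompson,PZ} and, by recent
work of Brieussel, Tessera and Zheng~\cite{BTZ}, all solvable groups of finite
Pr\"ufer rank. This paper goes in the opposite direction and asks what
diffusivity implies. We first recall the two problems which motivate it.

The first is a conjecture of Kozma, recorded in~\cite{BZ19}: the walk is
diffusive if and only if every harmonic function $h$ with $h(g)=o(|g|)$ is
constant. Brieussel and Zheng~\cite{BZ19} disproved the ``if'' part and left the
``only if'' part open. Its conclusion is known in examples, such as nilpotent
groups~\cite{HSC}, lamplighters~\cite{BDKY17} and some of their
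extensions~\cite{BZ19}.

The second concerns \emph{property $\HFD$}, which asks that every unitary
representation with non-zero reduced first cohomology have a non-zero finite
dimensional subrepresentation. Shalom~\cite{Shalom} proved that it is a
quasi-isometry invariant of amenable groups, and that an infinite amenable group
with this property virtually maps onto $\Z$. It is also the heart of Ozawa's
proof of Gromov's theorem~\cite{Ozawa}. Erschler asked whether diffusive groups
have property $\HFD$ \cite[Question~1.5]{Erschler}. Erschler and
Ozawa~\cite{EO} obtained it when $\limsup_n\PP(|w_n|\le c\sqrt n)>0$ for every
$c>0$, a condition which is not known to follow from diffusivity.

The general tool for such problems is the entropy inequality
\begin{equation}\label{eq:first}
\|(\delta_a-\delta_e)*\mu^{*n}\|_1\le C\left(H_\mu(n)/n\right)^{1/2},
\qquad a,e\in\supp\mu,
\end{equation}
see for instance~\cite{BDKY15}. For a diffusive walk it gives the rate
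$n^{-1/4}$, whereas both problems call for $n^{-1/2}$. In~\cite{BDKY17,BZ19} the
missing factor comes from explicit couplings, based on a projection to $\Z$.
Here we recover it with no geometric description of the group.

\subsection{Diffusive solvable groups}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated virtually solvable group, and $\mu$ an
admissible measure whose random walk is diffusive. Then
\begin{enumerate}
\item every $\mu$-harmonic function $h$ with $h(g)=o(|g|)$ is constant,
\item $G$ has property $\HFD$,
\item no subgroup of $G$ maps onto $\Z\wr\Z$.
\end{enumerate}
\end{theorem}

The first two points hold in a larger class. Recall that a group is an
\emph{FC-group} if all its conjugacy classes are finite.

\begin{definition}
A finitely generated group belongs to the class $\fF$ if each of its
non-trivial quotients has a non-trivial normal subgroup which is an FC-group.
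\end{definition}

The conjugacy classes are taken in the normal subgroup, so any abelian normal
subgroup qualifies. Hence $\fF$ contains the finitely generated virtually
solvable groups. It also contains their finitely generated extensions with FC
kernel, such as the diagonal products of wreath products $\Gamma_s\wr\Z$ with
finite lamp groups studied in~\cite{BZ21}.

The key observation is that the square root in \eqref{eq:first} disappears for
second differences along an abelian normal subgroup. If $a$ lies in such a
subgroup and $e,a,a^2\in\supp\mu$, then
\begin{equation}\label{eq:second}
\|(\delta_a-\delta_e)*(\delta_a-\delta_e)*\mu^{*n}\|_1\le C\,H_\mu(n)/n .
\end{equation}
The reason is that the walk contains two independent and commuting sources of
randomness in the subgroup, and each absorbs one difference. Second differences
are enough, because a sublinear function which is affine along the powers of $a$
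is constant along them. We obtain the following quantitative form of the first
point.

\begin{theorem}\label{thm:growth}
Let $G\in\fF$ and let $\mu$ be admissible. Assume that $H_\mu(n)=O(n^\alpha)$
and $L_\mu(n)=O(n^\beta)$, where $\frac12\le\alpha<1$ and $\frac12\le\beta\le1$.
Then every $\mu$-harmonic function $h$ with
\[
h(g)=o\left(|g|^{(1-\alpha)/\beta}\right)
\]
is constant.
\end{theorem}

The exponent is twice the one given on general groups by the entropy method
of~\cite{BDKY15}.

\subsection{Shalom's conjecture for Liouville groups}

Shalom conjectured that solvable groups of finite Hirsch length have property
$\HFD$, and conversely \cite[Section~6]{Shalom}. Both directions were disproved
in~\cite{BZ19}. The counterexample to the first is $(\Z/2\Z)\wr\Z^3$, which is
not Liouville~\cite{KV}. We show that this is the only obstruction. It is a
consequence of a statement in the spirit of Bieberbach's theorem, valid for
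arbitrary groups.

\begin{theorem}\label{thm:translations}
Let $\mu$ be an admissible Liouville measure on $G$, and $N$ a normal subgroup
which is an FC-group. Let $b$ be a $\mu$-harmonic cocycle for a unitary
representation $\pi$. Then $\pi(N)$ acts trivially on the closed span of $b(G)$.
Equivalently, $N$ acts on this space by translations in the affine action
defined by $b$.
\end{theorem}

The closest earlier results concern the FC-centre of $G$
\cite[Theorem~4.7]{Gournay} and locally normally finite kernels of maps onto
$\Z$~\cite{BZ19}. When $\pi$ has no finite dimensional subrepresentation, a
non-trivial translation has infinitely many independent conjugates. This leads
to the next definition.

\begin{definition}
A group has a \emph{large abelian section} if one of its quotients contains an
element whose normal closure is torsion-free abelian of infinite rank.
\end{definition}

\begin{corollary}\label{cor:shalom}
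Let $G\in\fF$ carry an admissible Liouville measure. If $G$ has no large abelian
section, then it has property $\HFD$. In particular, a finitely generated
virtually solvable group of finite Hirsch length has property $\HFD$ as soon as
one admissible measure on it is Liouville.
\end{corollary}

This gives a short proof of property $\HFD$ for polycyclic groups~\cite{Shalom}
and for solvable groups of finite Pr\"ufer rank~\cite{CT}, which are diffusive
and hence Liouville. Some algebraic hypothesis is needed: the group
$\mathrm{Sym}_{\mathrm{fin}}(\Z)\rtimes\Z$ is Liouville for its standard
generators and has Hirsch length one, but fails property $\HFD$~\cite{BZ19}.

\subsection{An entropy gap and a converse for finite Pr\"ufer rank}

It remains to exclude large abelian sections from diffusive groups.

\begin{theorem}\label{thm:gap}
Let $G$ be a finitely generated group with a large abelian section. For every
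admissible $\mu$ there is $c>0$ such that $H_\mu(n)\ge c\sqrt n\log n$ for all
large $n$.
\end{theorem}

Nothing is assumed about the action of $G$ on the section. The proof uses a
linear version of the evolving sets of Morris and Peres~\cite{MP}, in which
subspaces replace sets and the submodularity of entropy replaces the additivity
of measure.

\begin{corollary}\label{cor:threshold}
Let $G\in\fF$. If an admissible measure satisfies
\begin{equation}\label{eq:threshold}
\liminf_{n\to\infty}\frac{H_\mu(n)}{\sqrt n\log n}=0,
\end{equation}
then $G$ has property $\HFD$.
\end{corollary}

Theorem~\ref{thm:gap} and Corollary~\ref{cor:threshold} are both sharp. Indeed,
$\Z\wr\Z$ has a large abelian section, fails property $\HFD$~\cite{Shalom}, and
has entropy $O(\sqrt n\log n)$. Condition \eqref{eq:threshold} holds as soon as
the walk is diffusive along a subsequence of times, so it covers the lacunary
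diffusive groups of~\cite{EZ} which lie in $\fF$.

We also get a converse to the theorem of~\cite{BTZ} under a finiteness
condition. By Hall~\cite{Hall}, this condition is satisfied by all finitely
generated abelian-by-polycyclic groups.

\begin{corollary}\label{cor:converse}
Let $G$ be a finitely generated group which is virtually torsion-free solvable
and satisfies the ascending chain condition on normal subgroups. The following
are equivalent.
\begin{enumerate}
\item The group $G$ has finite Pr\"ufer rank.
\item Every admissible random walk on $G$ is diffusive.
\item Some admissible measure satisfies \eqref{eq:threshold}.
\end{enumerate}
\end{corollary}

\subsection{What remains open}

We do not solve the problems of Kozma and Erschler for all groups. Our results
show that a counterexample to either would lie outside $\fF$, and we know of no
diffusive group outside $\fF$. The method says nothing about infinite simple
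groups. We also do not know whether the chain condition can be removed from the
equivalence of the first two points of Corollary~\ref{cor:converse}.

\section{Review of entropy and harmonic cocycles}

\begin{notation}
All measures are finitely supported. We view signed measures as elements of the
group algebra $\R[G]$, and write $\nu(f)=\sum_g\nu(g)f(g)$. For $a\in G$ we set
$D_a=\delta_a-\delta_e$. The letters $c,C$ denote positive constants which do
not depend on time and may change from line to line.
\end{notation}

A function $h$, scalar or vector valued, is \emph{$\mu$-harmonic} if
$h(x)=\sum_s\mu(s)h(xs)$ for all $x$. Its left translates are then harmonic, and
\begin{equation}\label{eq:harm}
\nu(h)=(\nu*\mu^{*n})(h)\qquad\text{for all }\nu\in\R[G],\ n\ge0.
\end{equation}

\subsection{Entropy and rate of escape}

\begin{fact}[\cite{KV}]\label{fact:KV}
The sequence $H_\mu(n)$ is non-decreasing and concave, so $H_\mu(n)/n$ is
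non-increasing. The measure $\mu$ is Liouville if and only if $H_\mu(n)/n\to0$.
\end{fact}

Entropy and rate of escape can only decrease in a quotient group. Moreover, if
$S=\supp\mu$, then $\sum_g(2|S|)^{-|g|}\le2$, and Gibbs' inequality gives
\begin{equation}\label{eq:HL}
H_\mu(n)\le L_\mu(n)\log(2|S|)+\log2 .
\end{equation}

The next lemma is the classical argument of Ottaviani and
Hoffmann-J{\o}rgensen.

\begin{lemma}\label{lem:moment}
If $L_\mu(n)=O(n^\beta)$ with $\beta>0$, then
$\E\max_{k\le n}|w_k|^2=O(n^{2\beta})$.
\end{lemma}

\begin{proof}
Take $r=Cn^\beta$ such that $\PP(|w_k|>r)\le\frac14$ for all $k\le n$. Let
$\sigma$ be the first time at which $|w_k|>2r$. Given $\sigma=k\le n$, we have
$|w_k^{-1}w_n|\le r$, hence $|w_n|>r$, with probability at least $\frac34$.
Therefore $\PP(\sigma\le n)\le\frac13$. Steps have length at most one, so the
strong Markov property gives $\PP(\max_{k\le n}|w_k|>j(2r+1))\le3^{-j}$ for all
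$j\ge1$.
\end{proof}

We shall need to enlarge the support of $\mu$. When doing so, we keep the
original word length.

\begin{lemma}\label{lem:enlarge}
Given a finite set $F\subset G$, there are an integer $k$ and an admissible
measure $\tilde\mu$ with support containing $F\cup\{e\}$, such that
$\mu$-harmonic functions are $\tilde\mu$-harmonic and
\[
H_{\tilde\mu}(n)\le kH_\mu(n)+\log(kn+1),\qquad
\sum_g|g|^2\tilde\mu^{*n}(g)\le\E\max_{j\le kn}|w_j|^2 .
\]
\end{lemma}

\begin{proof}
Take $\tilde\mu=(\frac12\delta_e+\frac12\mu)^{*k}$ with $k$ large. Then
$\tilde\mu^{*n}$ is the law of $w_B$, where $B$ is a binomial variable with
values in $\{0,\dots,kn\}$, independent of the walk. We have
$H(w_B)\le H(w_B\mid B)+H(B)$ and $H(w_B\mid B)\le H_\mu(kn)\le kH_\mu(n)$.
\end{proof}

In particular, $\tilde\mu$ is Liouville when $\mu$ is.

\subsection{Harmonic cocycles}

Let $\pi$ be a unitary representation of $G$ on a Hilbert space $\cH$. A
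\emph{cocycle} is a map $b:G\to\cH$ with $b(gx)=b(g)+\pi(g)b(x)$. It defines the
affine isometric action $g\cdot v=\pi(g)v+b(g)$, and it is $\mu$-harmonic
exactly when $\mu(b)=0$. The closed span of $b(G)$ is $\pi$-invariant. We call
$\pi$ \emph{weakly mixing} if it has no non-zero finite dimensional
subrepresentation.

\begin{fact}[Guichardet, see {\cite[Section~2]{BZ19}}]\label{fact:HFD}
Let $\mu$ be admissible. The group $G$ has property $\HFD$ if and only if every
$\mu$-harmonic cocycle of a weakly mixing representation is zero.
\end{fact}

Extend $\pi$ linearly to $\R[G]$, so that $\|\pi(\kappa)\|\le\|\kappa\|_1$. The
cocycle relation gives
\begin{equation}\label{eq:cocycle}
(\kappa*\nu)(b)=\nu(G)\,\kappa(b)+\pi(\kappa)\,\nu(b),
\qquad \kappa,\nu\in\R[G].
\end{equation}
For a probability measure $m$, set $\Var_b(m)=m(\|b\|^2)-\|m(b)\|^2$. If $b$ is
harmonic, then $b(w_n)$ is a martingale, and orthogonality of its increments
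gives
\begin{equation}\label{eq:var}
\Var_b(\mu^{*n})=n\,\mu(\|b\|^2).
\end{equation}

\section{Commuting switches along a normal subgroup}\label{sec:switch}

Resampling the increments which fall in a normal subgroup is a standard way to
bound entropy from below, see~\cite{KV,EF}. The point of this section is to make
each such switch appear twice.

\subsection{Decomposition of the random walk}

\begin{notation}\label{not:switch}
Let $N$ be a normal subgroup of $G$ which is an FC-group, and let
$a\in N\setminus\{e\}$. Let $T$ be the finite set formed by $e$ and the
$N$-conjugates of $a$. We write $q=|T|$, $D=D_a$, and $\tau$ for the uniform
measure on $T$. We assume in this section that $T^2\subset\supp\mu$. Then
\[
\mu=\varepsilon\,\tau*\tau+(1-\varepsilon)\mu'
\]
for some $\varepsilon\in(0,1)$ and some probability measure $\mu'$.
\end{notation}

The measure $\tau$ is invariant under conjugation by $N$. As $N$ is normal, so
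is $\tau^x:=\delta_x*\tau*\delta_{x^{-1}}$ for every $x\in G$. All these measures
are therefore central in $\R[N]$.

Let $\omega_1,\omega_2,\dots$ be independent letters. Each is equal to a symbol
$\star$ with probability $\varepsilon$, and is otherwise an element of $G$ of law
$\mu'$. Let $x_n\in G$ be the ordered product of those letters among
$\omega_1,\dots,\omega_n$ which are not $\star$. Define random probability
measures
\[
\theta_n=\prod_{i\le n,\ \omega_i=\star}\tau^{x_{i-1}},
\qquad m_n=\theta_n*\delta_{x_n},
\]
where the product is a convolution and $\theta_0=\delta_e$. Thus $m_n$ is the
ordered convolution of the letters, with $\tau$ substituted for each $\star$.
Substituting $\tau*\tau$ instead gives $\theta_n*\theta_n*\delta_{x_n}$, because
the measures $\tau^x$ commute. Taking expectations, we get
\begin{equation}\label{eq:decomp}
\mu^{*n}=\E\,[\theta_n*m_n].
\end{equation}
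Since $\theta_n$ is central in $\R[N]$, it commutes with $D$, and
\begin{equation}\label{eq:split}
D*D*\mu^{*n}=\E\,[(D*\theta_n)*(D*m_n)].
\end{equation}

\begin{lemma}\label{lem:telescope}
Let $\Phi$ be a non-negative concave function on finitely supported probability
measures, such that $\Phi(\delta_g*m)=\Phi(m)$ for all $g$ and $m$. Then
\[
\varepsilon\sum_{k<n}\E\,[\Phi(\tau*m_k)-\Phi(m_k)]\le\Phi(\mu^{*n}).
\]
\end{lemma}

\begin{proof}
Let $m'_k$ be built from the letters $\omega_2,\dots,\omega_{k+1}$. It has the
law of $m_k$ and is independent of $\omega_1$. We have $m_{k+1}=\tau*m'_k$ if
$\omega_1=\star$, and $m_{k+1}=\delta_{\omega_1}*m'_k$ otherwise. Hence
\[
\E\,\Phi(m_{k+1})-\E\,\Phi(m_k)=\varepsilon\,\E\,[\Phi(\tau*m_k)-\Phi(m_k)],
\]
and the sum in the statement is at most $\E\,\Phi(m_n)$. Concavity and left
invariance give $\Phi(m_n)\le\Phi(\theta_n*m_n)$. By concavity again and
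\eqref{eq:decomp}, $\E\,\Phi(\theta_n*m_n)\le\Phi(\mu^{*n})$.
\end{proof}

\subsection{Second differences}

We first apply the lemma to the entropy.

\begin{proposition}\label{prop:second}
In the setting of Notation~\ref{not:switch}, for all $n\ge1$,
\begin{equation}\label{eq:theta}
\E\,\|D*\theta_n\|_1^2\le\frac{4q}{\varepsilon}\,\frac{H_\mu(n)}{n}.
\end{equation}
The same bound holds for $\|D*\mu^{*n}\|_1^2$ and for $\|D*D*\mu^{*n}\|_1$.
\end{proposition}

\begin{proof}
For any probability measure $m$, the difference $H(\tau*m)-H(m)$ is the average
over $t\in T$ of the relative entropy of $\delta_t*m$ with respect to $\tau*m$.
Keep the terms $t=a$ and $t=e$, and apply Pinsker's inequality:
\[
H(\tau*m)-H(m)\ge\frac1{2q}
\left(\|\delta_a*m-\tau*m\|_1^2+\|m-\tau*m\|_1^2\right)
\ge\frac1{4q}\|D*m\|_1^2 .
\]
As $\|D*m_k\|_1=\|D*\theta_k\|_1$, Lemma~\ref{lem:telescope} yields
$\sum_{k<n}\E\|D*\theta_k\|_1^2\le4qH_\mu(n)/\varepsilon$. The terms are
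non-increasing in $k$, since $\theta_{k+1}$ is the convolution of $\theta_k$ with
a probability measure. This proves \eqref{eq:theta}. Finally, \eqref{eq:decomp}
gives $\|D*\mu^{*n}\|_1\le\E\|D*\theta_n\|_1$, and \eqref{eq:split} gives
$\|D*D*\mu^{*n}\|_1\le\E\|D*\theta_n\|_1^2$.
\end{proof}

When $N$ is abelian we have $T=\{e,a\}$, and the last bound is
\eqref{eq:second}.

\section{Harmonic functions of slow growth}

Set $\gamma=(1-\alpha)/\beta$, with $\alpha$ and $\beta$ as in
Theorem~\ref{thm:growth}, so that $0<\gamma\le1$. Let $\mathcal S$ be the space
of $\mu$-harmonic functions with $h(g)=o(|g|^\gamma)$. It is invariant under left
translations. The following proposition does not require $G\in\fF$.

\begin{proposition}\label{prop:invariant}
Assume $H_\mu(n)=O(n^\alpha)$ and $L_\mu(n)=O(n^\beta)$. Let $N$ be a normal
subgroup which is an FC-group. Then $h(ax)=h(x)$ for all $h\in\mathcal S$,
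$a\in N$ and $x\in G$.
\end{proposition}

\begin{proof}
Fix $a\in N\setminus\{e\}$. By Lemmas~\ref{lem:moment} and~\ref{lem:enlarge},
there is a measure $\tilde\mu$ as in Notation~\ref{not:switch} for which the
functions of $\mathcal S$ are harmonic, and such that
$H_{\tilde\mu}(n)\le Cn^\alpha$ and $\sum_g|g|^2\tilde\mu^{*n}(g)\le Cn^{2\beta}$.
Put $\nu_n=D_a*D_a*\tilde\mu^{*n}$. By Proposition~\ref{prop:second},
\begin{equation}\label{eq:nu}
\|\nu_n\|_1\le Cn^{\alpha-1}.
\end{equation}

We must check that this small mass is not carried by unusually distant points.
Let $M_n=\big(\sum_g|g|^2|\nu_n(g)|\big)^{1/2}$. Since
$|\nu_{2n}|\le|\nu_n|*\tilde\mu^{*n}$, Minkowski's inequality gives
\[
M_{2n}\le M_n+\Big(\|\nu_n\|_1\sum_g|g|^2\tilde\mu^{*n}(g)\Big)^{1/2}
\le M_n+Cn^{\beta-(1-\alpha)/2}.
\]
The last exponent is at least $\frac14$. Summing a geometric series, we get
$M_n\le Cn^{\beta-(1-\alpha)/2}$ when $n$ is a power of $2$. For such $n$,
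H\"older's inequality and \eqref{eq:nu} yield
\[
\sum_g|g|^\gamma|\nu_n(g)|\le M_n^\gamma\,\|\nu_n\|_1^{1-\gamma/2}
\le Cn^{\gamma\beta-(1-\alpha)}=C.
\]

Let $h\in\mathcal S$ and $\eta>0$. There is $C_\eta$ such that
$|h(g)|\le\eta|g|^\gamma+C_\eta$ for all $g$. By \eqref{eq:harm},
\[
|h(a^2)-2h(a)+h(e)|=|\nu_n(h)|\le C\eta+C_\eta\|\nu_n\|_1 .
\]
Letting $n\to\infty$ and then $\eta\to0$ shows that the left-hand side is zero.

This holds for all $a\in N$ and $h\in\mathcal S$. Applied to $x^{-1}ax$ and
$h(x\,\cdot)$, it gives $h(a^2x)-2h(ax)+h(x)=0$ for all $x$. So
$j\mapsto h(a^jx)$ is affine. As $|a^jx|\le j|a|+|x|$ and $\gamma\le1$, it is
also $o(j)$, hence constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Let $K$ be the kernel of the action of $G$ on $\mathcal S$ by left translations.
The functions of $\mathcal S$ descend to $G/K$. There they are harmonic for the
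image of $\mu$ and satisfy the same growth condition, and the bounds on entropy
and rate of escape still hold. If $G/K$ were non-trivial, it would have a
non-trivial normal FC-subgroup. By Proposition~\ref{prop:invariant}, this
subgroup would act trivially on $\mathcal S$, contrary to the definition of $K$.
So $K=G$, and all functions in $\mathcal S$ are constant.
\end{proof}

\section{Harmonic cocycles on Liouville groups}

We now use \eqref{eq:split} in a different way. The first factor is still
controlled by the entropy, but the second is controlled by the variance of the
cocycle.

\begin{proof}[Proof of Theorem~\ref{thm:translations}]
Fix $a\in N\setminus\{e\}$. By Lemma~\ref{lem:enlarge}, we may assume that $\mu$
is as in Notation~\ref{not:switch}, still Liouville, and that $b$ is still
harmonic. Consider the random vector
\[
y_n=(D*m_n)(b)\in\cH .
\]

The function $\Var_b$ is non-negative and concave. It is left invariant because
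$G$ acts on $\cH$ by affine isometries. For a probability measure $m$, set
$z_t=(\delta_t*m)(b)$ and let $\bar z$ be the mean of $z_t$ over $t\in T$. The
law of total variance gives
\[
\Var_b(\tau*m)-\Var_b(m)=\frac1q\sum_{t\in T}\|z_t-\bar z\|^2
\ge\frac1{2q}\|z_a-z_e\|^2=\frac1{2q}\|(D*m)(b)\|^2 .
\]
By Lemma~\ref{lem:telescope} and \eqref{eq:var}, we get
$\sum_{k<n}\E\|y_k\|^2\le Cn$. In particular,
\begin{equation}\label{eq:y}
\liminf_{n\to\infty}\E\|y_n\|^2<\infty .
\end{equation}

The measure $D*m_n$ has total mass zero. So \eqref{eq:harm}, \eqref{eq:split}
and \eqref{eq:cocycle} give
\[
(D*D)(b)=(D*D*\mu^{*n})(b)=\E\,[\pi(D*\theta_n)\,y_n].
\]
By the Cauchy--Schwarz inequality and \eqref{eq:theta},
\[
\|(D*D)(b)\|^2\le\E\|D*\theta_n\|_1^2\cdot\E\|y_n\|^2
\le C\,\frac{H_\mu(n)}{n}\,\E\|y_n\|^2 .
\]
Fact~\ref{fact:KV} and \eqref{eq:y} show that $(D_a*D_a)(b)=0$. This holds for
every $a\in N$.

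Let $x\in G$ and $a'=x^{-1}ax\in N$. Then
$D_a*D_a*\delta_x=\delta_x*D_{a'}*D_{a'}$. Evaluate both sides on $b$ by means of
\eqref{eq:cocycle}. The left-hand side gives $(\pi(a)-1)^2b(x)$ and the
right-hand side gives $0$. The operator $\pi(a)-1$ is normal, so it has the same
kernel as its square. Thus $\pi(a)$ fixes $b(x)$ for every $x$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:shalom}]
Suppose that $G$ fails property $\HFD$. By Fact~\ref{fact:HFD}, there is a
non-zero harmonic cocycle $b$ for a weakly mixing representation $\pi$. We may
assume that $b(G)$ spans a dense subspace. Let $\bar G$ be the quotient of $G$
by the kernel of the affine action. It is non-trivial, and the image of $\mu$ is
Liouville.

Choose a non-trivial normal FC-subgroup $N$ of $\bar G$. By
Theorem~\ref{thm:translations}, it acts by translations. So $b$ restricts to an
injective homomorphism $N\to\cH$, with $b(gag^{-1})=\pi(g)b(a)$. In particular,
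$N$ is torsion-free abelian. Let $A$ be the normal closure of a non-trivial
element of $N$. The span of $b(A)$ is non-zero and invariant, and its dimension
is at most the rank of $A$. By weak mixing this rank is infinite, so $G$ has a
large abelian section.

For the last assertion, note that Hirsch length does not increase when passing
to subgroups and quotients.
\end{proof}

\begin{remark}
The proof gives an exact criterion. A Liouville group in $\fF$ fails property
$\HFD$ if and only if it has an affine isometric action, with weakly mixing
linear part, in which some element acts as a non-zero translation. The condition
is sufficient because limits of coboundaries vanish on $\ker\pi$.
\end{remark}

\section{Entropy and abelian sections of infinite rank}

\begin{notation}\label{not:cosets}
Let $A$ be a torsion-free abelian normal subgroup of $G$. We view it inside
$V=A\otimes\Q$, on which $G$ acts by conjugation. For a finite dimensional
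subspace $E\subset V$, we set $E^g=g^{-1}Eg$ and $A_E=A\cap E$, and we denote by
\[
h_n(E)=H(A_Ew_n)
\]
the entropy of the random coset $A_Ew_n$. Thus $h_n(0)=H_\mu(n)$, and
$h_n(0)-h_n(E)=H(w_n\mid A_Ew_n)$.
\end{notation}

We shall bound this conditional entropy from above and from below when $E$ is a
line.

\subsection{Evolving subspaces}

\begin{lemma}\label{lem:submodular}
For all $E$, $E'$ and $n\ge0$,
\[
h_n(E)+h_n(E')\ge h_n(E+E')+h_n(E\cap E')
\quad\text{and}\quad
h_{n+1}(E)\ge\sum_s\mu(s)\,h_n(E^s).
\]
\end{lemma}

\begin{proof}
Let $X=A_Ew_n$, $Y=A_{E'}w_n$ and $Z=A_{E+E'}w_n$. The pair $(X,Y)$ carries the
same information as $X\cap Y=A_{E\cap E'}w_n$. The coset $Z$ is a function of
$X$, and also a function of $Y$. So the first inequality is
$H(X,Y\mid Z)\le H(X\mid Z)+H(Y\mid Z)$. For the second, condition on the first
step $s$ and use $A_Esw=sA_{E^s}w$.
\end{proof}

\begin{proposition}\label{prop:evolving}
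Assume that $e\in\supp\mu$ and that $V$ has no non-zero finite dimensional
invariant subspace. Let $p$ be the least positive value of $\mu$. For an integer
$M\ge1$, set $\lambda=M/(M+1)$. Then for every finite dimensional subspace $E$,
\[
\sum_{n\ge0}(1-\lambda)\lambda^n\,H(w_n\mid A_Ew_n)
\le\frac{\dim E}{\sqrt{pM}}\,H_\mu(M).
\]
\end{proposition}

\begin{proof}
Let $J(E)=\sum_{n\ge0}(1-\lambda)\lambda^nh_n(E)$. The weights form a probability
distribution with mean $M$. By Fact~\ref{fact:KV} and Jensen's inequality,
$0\le J(E)\le J(0)\le H_\mu(M)$. By Lemma~\ref{lem:submodular}, the function $J$
is submodular and
\begin{equation}\label{eq:J}
J(E)\ge\lambda\sum_t\mu(t)\,J(E^t).
\end{equation}
Set $\kappa=(pM)^{-1/2}$, so that $\lambda(1+p\kappa^2)=1$. Define
\[
\Delta=\sup_E\big(J(0)\exp(-\kappa\dim E)-J(E)\big),
\]
which is finite and non-negative. We claim that $\Delta=0$.

Let $E$ have dimension $d\ge1$. It is not invariant, so $E^s\ne E$ for some
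$s\in\supp\mu$. Then $E+E^s$ and $E\cap E^s$ have dimensions $d+k$ and $d-k$ for
some $k\ge1$. In the sum in \eqref{eq:J}, isolate a mass $p$ at $t=e$ and a mass
$p$ at $t=s$, and use
\[
J(E)+J(E^s)\ge J(E+E^s)+J(E\cap E^s).
\]
The remaining mass $1-2p$ is carried by subspaces of dimension $d$. Bounding each
term by the definition of $\Delta$, we obtain
\[
\sum_t\mu(t)\,J(E^t)
\ge J(0)\exp(-\kappa d)\big(1-2p+2p\cosh(\kappa k)\big)-\Delta
\ge J(0)\exp(-\kappa d)(1+p\kappa^2)-\Delta .
\]
By \eqref{eq:J}, it follows that $J(0)\exp(-\kappa d)-J(E)\le\lambda\Delta$. This
is also true for $E=0$. Hence $\Delta\le\lambda\Delta$, which proves the claim.

Therefore
$J(0)-J(E)\le(1-\exp(-\kappa\dim E))J(0)\le\kappa\,H_\mu(M)\dim E$.
\end{proof}

\subsection{Proof of the entropy gap}

\begin{lemma}\label{lem:line}
Let $Z$ be a subgroup of $G$ containing an element $a$ of infinite order. Then
\[
H(w_n\mid Zw_n)\ge-\log\|D_a*\mu^{*n}\|_1 .
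\]
\end{lemma}

\begin{proof}
Let $P$ be the conditional law of $w_n$ on a coset $Zx$. It has finite support,
and the orbits of $\langle a\rangle$ are infinite. Summing along the orbit of a
point where $P$ is maximal gives $\max P\le\|D_a*P\|_1$. Hence
$H(P)\ge-\log\max P\ge-\log\|D_a*P\|_1$. Left multiplication by $a$ preserves
each coset, so the average of $\|D_a*P\|_1$ over the cosets is
$\|D_a*\mu^{*n}\|_1$. We conclude by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Passing to a quotient, we may assume that the normal closure $A$ of some element
$a$ is torsion-free abelian of infinite rank. Let $W$ be the union of the finite
dimensional invariant subspaces of $V=A\otimes\Q$. It is an invariant subspace
which does not contain $a$.

The space $V/W$ has no non-zero finite dimensional invariant subspace. Indeed,
let $E\subset V$ be finite dimensional, with invariant image in $V/W$. As
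$\supp\mu$ is finite, there is a finite dimensional invariant $W'\subset W$ such
that $E^s\subset E+W'$ for all $s\in\supp\mu$. Then $E+W'$ is invariant, so
$E\subset W$.

Replacing $G$ by $G/(A\cap W)$, we may thus assume that $W=0$ and $a\ne e$. By
Lemma~\ref{lem:enlarge}, we may also assume that $e,a,a^2\in\supp\mu$. Let $E$ be
the line spanned by $a$. For $n\ge M$, Lemma~\ref{lem:line},
Proposition~\ref{prop:second} and Fact~\ref{fact:KV} give
\[
H(w_n\mid A_Ew_n)\ge\frac12\log\frac{n}{CH_\mu(n)}
\ge\frac12\log\frac{M}{CH_\mu(M)} .
\]
In Proposition~\ref{prop:evolving}, all terms are non-negative and the times
$n\ge M$ have total weight $\lambda^M\ge\frac13$. Hence
\[
\frac16\log\frac{M}{CH_\mu(M)}\le\frac{H_\mu(M)}{\sqrt{pM}} .
\]
For large $M$, either $H_\mu(M)\ge M^{3/4}$, or the left-hand side is at least
$c\log M$. In both cases $H_\mu(M)\ge c\sqrt M\log M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
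Under \eqref{eq:threshold}, the measure $\mu$ is Liouville by
Fact~\ref{fact:KV}, and $G$ has no large abelian section by
Theorem~\ref{thm:gap}. So Corollary~\ref{cor:shalom} applies.
\end{proof}

\section{Applications to solvable groups}

Let $G$ be finitely generated and virtually solvable. Choose a solvable normal
subgroup $G_0$ of finite index, and let $(G_i)$ be its derived series. Each $G_i$
is normal in $G$. Denote by $A_i$ the quotient of $G_i/G_{i+1}$ by its torsion
subgroup. It is a torsion-free abelian normal subgroup of a quotient of $G$.

\begin{lemma}\label{lem:wreath}
If a subgroup of $G$ maps onto $\Z\wr\Z$, then $G$ has a large abelian section.
\end{lemma}

\begin{proof}
Let $\rho:\Gamma\to\Z\wr\Z$ be onto, with $\Gamma\le G$. Let $i$ be the largest
index such that $\rho(\Gamma\cap G_i)$ is non-trivial. This subgroup is normal in
$\Z\wr\Z$, so it contains a non-zero element $\rho(a)$ of the base group
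$\bigoplus_\Z\Z$, with $a\in\Gamma\cap G_i$. Let $t\in\Gamma$ lift the shift. The
elements $\rho(t^jat^{-j})$, $j\in\Z$, are linearly independent, and $\rho$ is
trivial on $\Gamma\cap G_{i+1}$. So the conjugates $t^jat^{-j}$ are linearly
independent in $A_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:HL} we have $H_\mu(n)=O(\sqrt n)$. The first point is
Theorem~\ref{thm:growth} with $\alpha=\beta=\frac12$. The second is
Corollary~\ref{cor:threshold}. The third follows from Theorem~\ref{thm:gap} and
Lemma~\ref{lem:wreath}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:converse}]
By \cite[Corollary~1.10]{BTZ}, centred finitely supported random walks on
finitely generated virtually solvable groups of finite Pr\"ufer rank are
diffusive. Symmetric measures are centred, so the first point implies the second.
The second implies the third by \eqref{eq:HL}.

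Assume the third, and take $G_0$ torsion-free. By the chain condition, each $A_i$
is the normal closure of finitely many elements. By Theorem~\ref{thm:gap}, the
normal closure of each of them has finite rank. So $G_0$ has finite Hirsch
length. By a theorem of Mal'cev, a torsion-free solvable group of finite Hirsch
length has finite Pr\"ufer rank, see \cite[Section~5.2]{LR}. The same then holds
for $G$.
\end{proof}

\begin{remark}
Jacoboni and Kropholler~\cite{JK} proved that a finitely generated solvable group
which has a Krull dimension and no section isomorphic to $\Z\wr\Z$ has finite
Hirsch length. By Lemma~\ref{lem:wreath}, for solvable $G$ the chain condition in
Corollary~\ref{cor:converse} can therefore be weakened to the existence of a
Krull dimension.
\end{remark}

\end{document}
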